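\documentclass[10pt,leqno]{amsart}
\usepackage{amssymb,mathtools}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\av}[1]{\langle #1\rangle}

\title[Stochastic Primitive Equations without Diffusivity]{Stochastic Primitive Equations without Diffusivity:\\ Global Regularity by Transport Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 35Q35; Secondary: 35Q86, 35R60, 60H15, 60H50, 76D03.}
\keywords{Primitive equations, horizontal viscosity, zero diffusivity, transport noise, regularization by noise}

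\begin{document}

\begin{abstract}
We prove that the 3D primitive equations with horizontal or full viscosity and without any thermal diffusivity have unique global strong solutions if the temperature is subject to a Stratonovich transport noise with non-vanishing vertical shear. The result holds with probability one, for all smooth data and forces, and for noise of arbitrarily small intensity. The noise is smooth, is driven by two scalar Brownian motions, and conserves all $L^q$ norms of the temperature. The main step shows that along particle trajectories the noise restores the horizontal derivative lost by the vertical velocity, up to a single logarithm. Its proof combines an induction on time scales, an It\^o--Tanaka argument in a frozen Lagrangian frame, and the divergence structure of the Hessian determinant.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

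The primitive equations are the standard model for the large-scale motion of the ocean and the atmosphere. Their global regularity theory for large data rests on diffusion of the temperature in at least one direction. This diffusion is an eddy diffusion: it stands in for stirring by unresolved scales. Stochastic models represent the same stirring by transport noise, which is conservative. It is therefore natural to ask whether transport noise can take over the role of the diffusivity. We show that it can, even if it is very weak and there is no vertical viscosity.

\subsection{Primitive equations without diffusivity}

Let $M=\TT^2\times(-d,0)$ and let $W=(W^1,W^2)$ be a planar Brownian motion. For the horizontal velocity $v$, the vertical velocity $w$, the temperature $T$ and the pressure $p$ we consider
\begin{equation}\label{eq:PE}
\begin{aligned}
dv+\big[v\cdot\nabla_Hv+w\partial_zv+k_0v^\perp+\rho_0^{-1}\nabla_Hp\qquad&\\
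-\nu_v\Delta_Hv-\nu_z\partial_{z}^2v\big]dt+\sigma_0\nabla_Hv\circ dW&=f_v\,dt,\\
dT+\big[v\cdot\nabla_HT+w\partial_zT\big]dt+\sigma(z)\nabla_HT\circ dW&=f_T\,dt,\\
\partial_zp=-g\rho_0\big(1-\beta_T(T-T_r)\big),\qquad \dv_Hv+\partial_zw&=0,
\end{aligned}
\end{equation}
together with
\begin{equation}\label{eq:bc}
w=0,\quad \nu_z\partial_zv=0\quad\text{for }z\in\{-d,0\},\qquad (v,T)(0)=(v_0,T_0).
\end{equation}
Here $\nabla_HT\circ dW=\sum_{i=1}^2\partial_{x_i}T\circ dW^i$ in the Stratonovich sense. The constants satisfy $\nu_v,\rho_0,g,\beta_T>0$, $\nu_z\ge0$ and $k_0,\sigma_0,T_r\in\R$, and $\sigma\in C^\infty([-d,0])$.

In It\^o form the second equation contains the term $\frac12\sigma^2\Delta_HT$. This term gives no smoothing. For $f_T=0$ the function $T(t)$ is a rearrangement of $T_0$ by a volume-preserving diffeomorphism.

\subsection{Previous results - deterministic}

The mathematical theory goes back to Lions, Temam and Wang \cite{LTW}. Global strong solutions for full viscosity and diffusivity were obtained by Cao and Titi \cite{CT07}. For full viscosity, either vertical or horizontal diffusivity is enough \cite{CT12,CLT14a,CLT14b}; see \cite{LY,WZ} for physical boundary conditions. Cao, Li and Titi then removed the vertical viscosity, first with horizontal \cite{CLT16,CLT17} and later with vertical diffusivity \cite{CLT20}.

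None of these results covers zero diffusivity. In that case, for the 2D system, local well-posedness under strict stratification and the stability of a stratified state are studied in \cite{LWD,LW}. For the 2D Boussinesq system, by contrast, viscosity alone gives global regularity \cite{Chae,HL}.

The difference is caused by the hydrostatic balance. At high horizontal frequencies it gives $w\approx(-\partial_z^2)^{-1}T$ up to a constant factor. Thus $w$ is no smoother than $T$ in the horizontal variables, and $\nabla_Hw\,\partial_zT$ is a term of Riccati type in the equation for $\nabla_HT$.

\subsection*{Previous results - stochastic}

For full viscosity and diffusivity, global pathwise solutions were constructed in \cite{DGTZ}, and transport noise was included in \cite{BS,AHHS}. The work closest to ours is that of Saal and Slav\'ik \cite{SS}. They prove global well-posedness with horizontal viscosity and horizontal diffusivity on a bounded cylinder. Their transport noise may depend on $z$ in the temperature equation, and it has to be small compared with the dissipation. In all of these papers the regularity comes from the dissipation.

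Transport noise is known to delay or suppress blow-up in several fluid models, including the 3D Navier--Stokes equations \cite{FL,FGL,Ag}. There the noise is strong, acts on small scales and is chosen according to the size of the data, and the conclusion holds with high probability.

For linear transport equations, Flandoli, Gubinelli and Priola \cite{FGP} obtained almost sure regularization by the It\^o--Tanaka trick, which we also use. The smoothing of $z$-averages by the operator $z\nabla_H\circ dW$ is the subject of the stochastic averaging lemmas of Lions, Perthame and Souganidis \cite{LPS}. A related effect of white noise dispersion was found by Debussche and Tsutsumi \cite{DT}.

\subsection{Main results}

Throughout we assume
\begin{equation}\label{eq:data}
\begin{gathered}
v_0,T_0\in C^\infty(\overline M),\qquad f_v,f_T\in C([0,\infty);C^\infty(\overline M)),\\
\dv_H\int_{-d}^0v_0\,dz=0,\qquad \nu_z\partial_zv_0=0\ \text{ for }z\in\{-d,0\}.
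\end{gathered}
\end{equation}
Solutions are understood in the sense of Definition \ref{def:sol}. The exponent $24$ below is only a convenient large number.

\begin{theorem}[Maximal existence]\label{thm:max}
Under \eqref{eq:data} there is a unique maximal pathwise solution $(v,T,\tau_*)$ of \eqref{eq:PE}--\eqref{eq:bc}. On $\{\tau_*<\infty\}$ one has $\sup_{t<\tau_*}\|T(t)\|_{W^{2,24}}=\infty$. If $\nu_z=0$, then $v(t),T(t)\in C^\infty(\overline M)$ for $t<\tau_*$.
\end{theorem}

\begin{theorem}[Global existence]\label{thm:global}
Let $\nu_z\ge0$, assume \eqref{eq:data}, and let
\begin{equation}\label{eq:shear}
\sigma'(z)\neq0\qquad\text{for all }z\in[-d,0].
\end{equation}
Then $\tau_*=\infty$ almost surely. For every $t_*>0$ there are $C,c>0$ such that
\begin{equation}\label{eq:tail}
\PP\Big(\sup_{t\le t_*}\|T(t)\|_{W^{2,24}(M)}>N\Big)\le CN^{-c},\qquad N\ge1.
\end{equation}
\end{theorem}

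For example, one may take $\sigma_0=0$ and $\sigma(z)=\varepsilon z$ with any $\varepsilon\ne0$. The same noise then works for all data and forces. Compared with \cite{SS}, the diffusivity and the smallness of the noise are both removed. On the other hand, our lateral boundary conditions are periodic, and the noise in the momentum equation has constant coefficients. We make no claim for constant $\sigma$.

The idea of the proof is as follows. If a strong norm of $T$ is at most $N$, then $\nabla_Hw$ is bounded only by a power of $N$. We show that particle trajectories nevertheless separate at a rate $O(\log N)$, as they do for the 2D Euler equations. A logarithmic argument in the spirit of \cite{BKM} then excludes blow-up.

To obtain this rate, note that the value of $\nabla_Hw$ felt by a particle is essentially an integral of $\nabla_HT$ over its water column. By \eqref{eq:shear}, the layer at vertical distance $\zeta$ performs a Brownian motion of amplitude about $\zeta$ relative to the particle. We prove that each dyadic layer contributes $O(1)$ to the rate.

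There are two obstacles. First, the layers are bent by $w$, whose regularity is the very thing in question. We handle this by an induction on time scales. Second, the It\^o--Tanaka trick produces double Riesz transforms of $T$. Estimating them pointwise would cost a second logarithm, which we cannot afford. We bound them in time average by a null structure.

\subsection{Organization of the paper}

Section \ref{sec:pre} contains the notation and the reformulation of the system. In Section \ref{sec:max} we estimate the velocity generated by a given temperature and prove Theorem \ref{thm:max}. That section is pathwise and does not use \eqref{eq:shear}. In Section \ref{sec:global} we estimate the stochastic flow and prove Theorem \ref{thm:global}.

\section{Preliminaries}\label{sec:pre}

\subsection{Function spaces and notations}

The shift $x\mapsto x+\sigma_0W_t$ reduces the problem to $\sigma_0=0$. It preserves \eqref{eq:shear}, and it makes the forces adapted without changing their spatial norms. After rescaling we may assume that $M=\TT^2\times(0,1)$, that the viscosities are $1$ and $\nu\ge0$, and that $\partial_zp=\theta$, where $\theta$ is a multiple of $T$. The forces are then called $f$ and $f_\theta$.

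We fix $t_*>0$. The constants in $\lesssim$ and $O(\cdot)$ are deterministic. They may depend on $t_*$, the data, the coefficients and, unless stated otherwise, on integrability exponents. They never depend on the parameters $N,h,\zeta,m$ introduced below.

From now on $\nabla,\dv,\Delta$ are horizontal, $D$ is the full spatial gradient, $\Delta_\nu=\Delta+\nu\partial_z^2$ and $u=(v,w)$. We write $\|\cdot\|_q$ for the norm of $L^q(M)$, $L^q_{t,x,z}$ for the space-time Lebesgue space, and $\overline F$ for the vertical mean of $F$.

Let $P_k$, $k=1,2,4,\dots$, be the horizontal Littlewood--Paley projections, with all low frequencies contained in $P_1$. Put $\|F\|_{\cC^s}=\sup_kk^s\|P_kF\|_\infty$. We use the standard product estimates \cite[Chapter 2]{BCD}
\[
\|FG\|_{\cC^s}\lesssim\|F\|_\infty\|G\|_{\cC^s}+\|G\|_\infty\|F\|_{\cC^s}\ \ (s>0),\qquad
\|FG\|_{\cC^0}\lesssim\|F\|_{\cC^0}\|G\|_{\cC^{1/4}}.
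\]

Let $\mathcal H=(\partial_t-\Delta_\nu)^{-1}$ with zero initial value. If $\nu>0$, we impose Neumann or Dirichlet conditions, which reduce to periodic ones by reflection. Besides the $L^r$--$L^q$ smoothing of the horizontal heat semigroup we need two facts. By maximal regularity \cite[Chapter IV]{LSU}, $\nabla^2\mathcal H$ is bounded on $L^q_{t,x,z}$ for $1<q<\infty$, also with a weight $e^{-\lambda t}$ and uniformly in $\lambda\ge0$. If $\nu>0$, the same holds for $D^2\mathcal H$. Moreover, Bernstein's inequality gives
\begin{equation}\label{eq:heat}
\sup_t\|P_k\mathcal HF\|_\infty\lesssim\min\Big\{k^{-2}\sup_t\|P_kF\|_\infty,\ k^{-7/4}\big\|\sup_z|F|\big\|_{L^{16}_{t,x}}\Big\}.
\end{equation}

\subsection{Reformulation}

Write $p=p_s+\tilde p$, where $\partial_z\tilde p=\theta$ and $\tilde p$ has vertical mean zero. The momentum equation becomes
\begin{equation}\label{eq:v}
\begin{gathered}
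(\partial_t-\Delta_\nu)v+\nabla(p_s+\tilde p)=R_0:=f-v\cdot\nabla v-w\partial_zv-k_0v^\perp,\\
w=-\int_0^z\dv v\,dz',\qquad -\Delta p_s=\dv\big(\dv\overline{v\otimes v}+k_0\overline v^\perp-\overline f\big).
\end{gathered}
\end{equation}
The shear $\omega=\partial_zv$ solves
\begin{equation}\label{eq:omega}
(\partial_t+u\cdot D-\Delta_\nu)\omega+k_0\omega^\perp=(\dv v)\omega-\omega\cdot\nabla v-\nabla\theta+\partial_zf.
\end{equation}
Let $\cG=(-\partial_z^2)^{-1}$ with Dirichlet conditions. Its kernel $\cG(z,z')=\min(z,z')-zz'$ is Lipschitz. Put $\mathcal IF=\int_0^z(F-\overline F)\,dz'$. Then $w=-\dv\mathcal Iv$ and $\mathcal Ip=-\cG\theta$. Applying $-\dv\mathcal I$ to \eqref{eq:v} gives
\begin{equation}\label{eq:w}
(\partial_t-\Delta_\nu)w=-\Delta\cG\theta+\dv S,\qquad S=\mathcal I\big(\dv(v\otimes v)+k_0v^\perp-f\big)+wv.
\end{equation}

The temperature equation reads $d\theta+u\cdot D\theta\,dt+\sigma(z)\nabla\theta\circ dW=f_\theta\,dt$. Put $F^\sharp(t,x,z)=F(t,x+\sigma(z)W_t,z)$. By the It\^o--Wentzell formula, the equation is equivalent to
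\begin{equation}\label{eq:theta}
\partial_t\theta^\sharp+\big(v^\sharp-\sigma'(z)w^\sharp W_t\big)\cdot\nabla\theta^\sharp+w^\sharp\partial_z\theta^\sharp=f_\theta^\sharp .
\end{equation}
The vector field in \eqref{eq:theta} is divergence free and tangent to $\partial M$. In particular,
\begin{equation}\label{eq:maxpr}
\|\theta(t)\|_\infty\le K:=\|\theta_0\|_\infty+t_*\sup_{s\le t_*}\|f_\theta(s)\|_\infty,\qquad t\le t_*.
\end{equation}

\subsection{Notion of solution}

We work on a stochastic basis $(\Omega,\cF,(\cF_t),\PP)$ satisfying the usual conditions. For a bounded stopping time $\tau$ we write $\E_\tau=\E[\,\cdot\,|\cF_\tau]$ and $\|Y\|_{q|\tau}=(\E_\tau|Y|^q)^{1/q}$.

\begin{definition}\label{def:sol}
A \emph{local pathwise solution} consists of a stopping time $\tau_*>0$ and adapted processes $v,\theta$ on $[0,\tau_*)$ such that, almost surely,
\[
v\in C([0,\tau_*);L^2),\quad u\in L^{24}_{\rm loc}([0,\tau_*);W^{2,24}),\quad \theta\in C([0,\tau_*);W^{2,24}),
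\]
and \eqref{eq:v}, \eqref{eq:theta} hold together with the initial and boundary conditions. It is \emph{maximal} if it has no proper extension, and \emph{global} if $\tau_*=\infty$ almost surely.
\end{definition}

\section{Existence of maximal solutions}\label{sec:max}

\subsection{Estimates}

For $N\ge3$ we put
\[
L=\log N,\qquad N_*=N^{14/15}.
\]
The exact powers of $L$ in \eqref{eq:V2} are essential in Section \ref{sec:global}.

\begin{proposition}\label{prop:V}
Let $t_1\le t_*$, and let $\theta$ be a function on $[0,t_1]\times M$ with $\|\theta(t)\|_\infty\le K$ and $\|\theta(t)\|_{W^{2,24}}\le N$. Then \eqref{eq:v} has a unique solution on $[0,t_1]$ with $v(0)=v_0$ and $u\in L^{24}(0,t_1;W^{2,24})$. Uniformly in time,
\begin{gather}
\|v\|_{\cC^{1/4}}+\|w\|_{\cC^0}\lesssim1,\label{eq:V1}\\
\|\nabla v\|_\infty+\|w\|_\infty\lesssim L,\qquad \|\omega\|_\infty+\|S\|_{\cC^0}\lesssim L^{1/2},\label{eq:V2}\\
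\|u\|_{\cC^{7/4}}+\|\theta\|_{\cC^{7/4}}+\|S\|_{\cC^{3/4}}+\|\omega\|_{\cC^{1/4}}\lesssim N_*.\label{eq:V3}
\end{gather}
Moreover, for every $q<\infty$,
\begin{equation}\label{eq:V4}
\|D^2v\|_{L^q_{t,x,z}}+\|\nabla S\|_{L^q_{t,x,z}}\lesssim N_*,\qquad \|u\|_{L^{24}(0,t_1;W^{2,24})}\lesssim N.
\end{equation}
\end{proposition}

\begin{proof}
The difference of two solutions $v_1,v_2$ with temperatures $\theta_1,\theta_2$ satisfies
\begin{multline}\label{eq:diff}
\tfrac{d}{dt}\|v_1-v_2\|_2^2+\|\nabla(v_1-v_2)\|_2^2\\
\lesssim(1+\|Dv_1\|_\infty^2)\|v_1-v_2\|_2^2+\|\theta_1-\theta_2\|_2^2 .
\end{multline}
This gives uniqueness, and by approximation it allows us to assume that $\theta$ is smooth.

For $\nu>0$ a local solution in $L^q_tW^{2,q}$, for all $q<\infty$, is obtained by contraction from maximal regularity. For $\nu=0$ a local smooth solution is obtained by the energy method, cf.\ \cite{Saal}. Indeed, the Moser commutator estimate and $\|w\|_{H^j}\lesssim\|\nabla v\|_{H^j}$ give, for each $j$,
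\begin{equation}\label{eq:Hj}
\tfrac d{dt}\|v\|_{H^j}^2+\|\nabla v\|_{H^j}^2\le C_j\big((1+\|u\|_{W^{1,\infty}}^2)\|v\|_{H^j}^2+\|\theta\|_{H^j}^2+1\big).
\end{equation}
In both cases the asserted bounds allow us to continue the solution, so it suffices to prove them a priori. Since $W^{2,24}\subset C^{15/8}$, interpolation with $L^\infty$ gives
\[
\|D\theta\|_\infty\lesssim\Theta:=N^{8/15},\qquad\|\theta\|_{\cC^{7/4}}\lesssim N_*.
\]
Steps 1--4 use only $\|\theta\|_\infty\le K$. The bound in Step 1, and its logarithmic use in Step 2, are ideas of Cao, Li and Titi \cite{CLT16}.

\smallskip
\textbf{Step 1}: $\|v\|_q\le C\sqrt q$ with $C$ independent of $q\ge4$.\\
The energy estimate bounds $v$ in $L^\infty_tL^2$ and $\nabla v$ in $L^2_{t,x,z}$. We normalize $p_s$ to have mean zero. By \eqref{eq:v},
\[
\|p_s\|_4\lesssim\|\nabla p_s\|_{4/3}\lesssim1+\|v\|_4\|\nabla v\|_2,\qquad\|\nabla p_s\|_2\lesssim1+\||v|\nabla v\|_2 .
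\]
We test \eqref{eq:v} with $|v|^2v$ and integrate the pressure term by parts. This gives
\[
\tfrac d{dt}\|v\|_4^4+\||v|\nabla v\|_2^2\lesssim(1+\|\nabla v\|_2^2)(1+\|v\|_4^4).
\]
Hence $\int_0^{t_1}\|\nabla p_s\|_2^2\,dt\lesssim1$.

Next we test with $|v|^{q-2}v$ and put $F=|v|^{q/2}$. For the rest of this step the constants do not depend on $q$. The horizontal dissipation is
\[
\mathcal D=\int_M|v|^{q-2}\big(|\nabla v|^2+(q-2)|\nabla|v||^2\big)\ge\tfrac2q\|\nabla F\|_2^2 .
\]
After an integration by parts, the term with $\tilde p$ is at most $\frac12\mathcal D+Cq\int_M|v|^{q-2}$. By the planar Gagliardo--Nirenberg inequality,
\[
\int_M|\nabla p_s||v|^{q-1}\lesssim\|\nabla p_s\|_2\|F\|_2\big(\|F\|_2+\|\nabla F\|_2\big)^{1-2/q}.
\]
By Young's inequality, $y=1+\|v\|_q^q$ therefore satisfies
\[
y'\lesssim(1+\|\nabla p_s\|_2^2)\big(qy+q^2y^{q/(q+2)}\big).
\]
Gronwall's lemma gives $y^{2/(q+2)}\lesssim q$, which is the claim.

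\smallskip
\textbf{Step 2}: $\omega$ is bounded in $L^\infty_tL^q$ for each $q<\infty$, and $\nabla\omega$ in $L^2_{t,x,z}$.\\
Let $a_r=\|\sup_z|v|\|_{L^r_x}$ for $r\ge4$. We have $a_r^r\le\|v\|_r^r+r\|v\|_{2r-2}^{r-1}\|\omega\|_2$, so Step 1 gives $a_r\le C\sqrt r\,(1+\|\omega\|_2)^{1/r}$.

Test \eqref{eq:omega} with $|\omega|^{q-2}\omega$ and integrate by parts horizontally. The stretching terms are bounded by a multiple of $\int_M|v||\omega|^{q-1}|\nabla\omega|$. For $q=2$ this integral is at most
\[
Ca_r\|\omega\|_2^{1-2/r}(\|\omega\|_2+\|\nabla\omega\|_2)^{1+2/r}.
\]
Hence
\[
\tfrac d{dt}\|\omega\|_2^2+\|\nabla\omega\|_2^2\le C\big(1+a_r^{2r/(r-2)}\big)(1+\|\omega\|_2^2),
\]
with $C$ independent of $r$. The choice $r=4+\log(1+\|\omega\|_2)$ gives $a_r^{2r/(r-2)}\lesssim r$, and the case $q=2$ follows. In particular $a_r\lesssim1$ for each fixed $r$. For general $q$ put $F=|\omega|^{q/2}$ and use $\int_M|v|^2F^2\lesssim a_4^2\|F\|_2(\|F\|_2+\|\nabla F\|_2)$.

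\smallskip
\textbf{Step 3}: $V:=\sup_z|\nabla v|$ is bounded in $L^q_{t,x}$ for each $q<\infty$, and $v$ in $L^\infty_tC^{1/4}(\overline M)$.\\
Let $q$ be large. By Step 1, $p_s+\tilde p$ is bounded in $L^\infty_tL^q$. By Step 2, $\|R_0\|_{L^q_zL^{q/2}_x}\lesssim1+\|\nabla v\|_q$. The operator $\nabla e^{t\Delta_\nu}\colon L^q_zL^{q/2}_x\to L^q$ has norm $O(t^{-1/2-1/q})$. Thus Duhamel's formula and maximal regularity give
\[
\|e^{-\lambda t}\nabla v\|_{L^q_{t,x,z}}\lesssim1+\lambda^{-1/2+1/q}\|e^{-\lambda t}\nabla v\|_{L^q_{t,x,z}}.
\]
For large $\lambda$ this bounds $\nabla v$ in $L^q_{t,x,z}$. The bound on $V$ follows from
\[
\int_{\TT^2}V^q\le\|\nabla v\|_q^q+q\|\nabla v\|_{2q-2}^{q-1}\|\nabla\omega\|_2.
\]
Since $|w|\le2V$, the function $R_0$ is bounded in every $L^q_{t,x,z}$. By Duhamel's formula, $|\nabla|^{1/2}v$ is bounded in $L^\infty_tL^q$. Together with Step 2 this bounds $v(t)$ in $H^{1/2,q}(M)\subset C^{1/4}(\overline M)$.

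\smallskip
\textbf{Step 4}: $\|\omega\|_q\le C\sqrt q$ with $C$ independent of $q\ge4$.\\
Let $\gamma(t,x)$ solve $(\partial_t-\Delta)\gamma=3V$ with $\gamma(0)=0$. By Step 3, $\gamma$ and $\nabla\gamma$ are bounded. The function $F=e^{-\gamma}\omega$ satisfies
\begin{multline*}
(\partial_t+u\cdot D-\Delta_\nu)F+k_0F^\perp=\big[(\dv v)F-F\cdot\nabla v-3VF\big]\\
+2\nabla\gamma\cdot\nabla F+(|\nabla\gamma|^2-v\cdot\nabla\gamma)F-e^{-\gamma}(\nabla\theta-\partial_zf).
\end{multline*}
Test with $|F|^{q-2}F$. The bracket gives a non-positive contribution. The term with $\nabla F$ is absorbed by the dissipation, and $\nabla\theta$ is treated like $\nabla\tilde p$ in Step 1. We obtain $\frac d{dt}\|F\|_q^2\le C(\|F\|_q^2+q)$.

\smallskip
\textbf{Step 5}: Bounds for $\|\omega\|_\infty$ and $D^2v$.\\
Let $A=1+\sup_t\|\omega\|_\infty$ and $H=2+\sup_t\|\omega\|_{C^{1/4}(\overline M)}$. Averaging over balls of radius $H^{-4}$ gives $\|\omega\|_\infty\lesssim H^{12/r}\|\omega\|_r+1$, uniformly in $r\ge4$. Step 4 with $r=4+\log H$ yields
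\begin{equation}\label{eq:AH}
A^2\lesssim\log H.
\end{equation}
Let $q$ be large. By Step 3, $R_0$ and $\nabla p_s$ are bounded in $L^q_{t,x,z}$. Hence $\|\nabla^2v\|_{L^q_{t,x,z}}\lesssim\Theta$. If $\nu>0$, maximal regularity gives the same bound for $D^2v$ and $\partial_tv$, and therefore $H\lesssim\Theta$.

If $\nu=0$, then $\varpi=\partial_z\omega$ solves
\begin{multline*}
(\partial_t+u\cdot D-\Delta)\varpi+k_0\varpi^\perp=2(\dv v)\varpi-\varpi\cdot\nabla v\\
+(\dv\omega)\omega-2\omega\cdot\nabla\omega-\nabla\partial_z\theta+\partial_z^2f .
\end{multline*}
Test with $|\varpi|^{q-2}\varpi$, and integrate by parts in the terms containing $\nabla v$ or $\nabla\partial_z\theta$. Since $v$ is bounded, $y=(\Theta^2+\|\varpi\|_q^2)^{1/2}$ satisfies
\[
y'\lesssim y+A\|\nabla\omega\|_q .
\]
On the other hand, by \eqref{eq:omega},
\[
(\partial_t-\Delta)\omega=\dv R_1+R_2-w\varpi,
\]
where $R_1$ is bounded in $L^\infty_tL^q$, $R_2$ is bounded in $L^q_{t,x,z}$, and $\|w\varpi\|_{L^q_zL^{q/2}_x}\lesssim\|V\|_{L^q_x}\,y$. As in Step 3, this gives
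\[
\|e^{-\lambda t}\nabla\omega\|_{L^q_{t,x,z}}\lesssim1+\|e^{-\lambda t}y\|_{L^q_t},\qquad H\lesssim\sup_ty .
\]
We combine the first of these with the inequality for $y'$, taking $\lambda$ to be a large multiple of $A$. The result is
\[
H+\sup_ty+\|\nabla\omega\|_{L^q_{t,x,z}}\lesssim\Theta e^{CA}.
\]
Now \eqref{eq:AH} gives $A^2\lesssim L+A$. So for every $\nu\ge0$ we have $A\lesssim L^{1/2}$ and $H+\|D^2v\|_{L^q_{t,x,z}}\lesssim N_*$.

\smallskip
\textbf{Step 6}: The remaining bounds.\\
We have $|R_0|\lesssim L^{1/2}(1+V)$. Hence \eqref{eq:heat} gives
\[
\|P_kv\|_\infty\lesssim k^{-1}\Big(\min(1,\Theta/k)+\sup_t\|P_k(v\otimes v)\|_\infty\Big)+L^{1/2}k^{-7/4}.
\]
By Step 3, $\|P_k(v\otimes v)\|_\infty\lesssim k^{-1/4}$. It follows that $\|v\|_{\cC^1}\lesssim L^{1/2}$ and, by summation over $k$, that $\|\nabla v\|_\infty\lesssim L$. Using the inequality once more gives $\|v\|_{\cC^{7/4}}\lesssim\Theta$, and so $\|w\|_{\cC^{3/4}}\lesssim\Theta$.

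Since $|S|\lesssim1+V$, \eqref{eq:w} and \eqref{eq:heat} give $\|w\|_{\cC^0}\lesssim1$. Hence $\|w\|_\infty\lesssim L$. The product estimates now yield $\|S\|_{\cC^0}\lesssim L^{1/2}$ and $\|S\|_{\cC^{3/4}}\lesssim\Theta$. Then \eqref{eq:w} and \eqref{eq:heat} give $\|w\|_{\cC^{7/4}}\lesssim N_*$. The bound on $\nabla S$ follows from the definition of $S$.

Finally, $D\partial_zw=-D\dv v$, and maximal regularity in \eqref{eq:w} gives $\|\nabla^2w\|_{L^{24}_{t,x,z}}\lesssim N$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:max}}

Fix a path of $W$. Suppose that a solution is known on $[0,t_1]$, where $t_1=0$ is allowed, and let $N_1=3+\sup_{t\le t_1}\|\theta(t)\|_{W^{2,24}}$. Consider the extensions of $\theta$ to $[0,t_1+\varepsilon]$ that satisfy \eqref{eq:maxpr} and $\|\theta(t)\|_{W^{2,24}}\le N$. They form a complete set for the metric of $L^\infty_tL^2$.

Given such an extension, take $u$ from Proposition \ref{prop:V} and solve \eqref{eq:theta}. The map $F\mapsto F^\sharp$ is an isomorphism of each Sobolev space, with bounds depending only on $|W_t|$. Moreover, $\int_{t_1}^{t_1+\varepsilon}\|u\|_{W^{2,24}}\,dt\lesssim N\varepsilon^{23/24}$. By the standard transport estimate, the new temperature is continuous in $W^{2,24}$ and belongs to the same set, provided that $N/N_1$ is large and then $\varepsilon$ is small.

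The difference of two solutions of \eqref{eq:theta} satisfies
\[
\tfrac d{dt}\|\theta_1-\theta_2\|_2\le\|D\theta_1\|_\infty\|u_1-u_2\|_2 .
\]
Together with \eqref{eq:diff}, this shows that the map is a contraction for small $\varepsilon$, and it also gives uniqueness.

The step $\varepsilon$ depends only on $N_1$ and $\sup_{t\le t_*}|W_t|$. This yields the maximal solution and the blow-up criterion. The iteration is measurable and the solution up to time $t$ depends only on $W|_{[0,t]}$. So the solution is adapted and $\tau_*$ is a stopping time.

Let $\nu=0$. Along the iteration, $\|u\|_{W^{1,\infty}}$ and $\|D\theta\|_\infty$ stay bounded. Hence \eqref{eq:theta} gives
\[
\tfrac d{dt}\|\theta^\sharp\|_{H^j}\le C(j,N,W)\big(\|\theta^\sharp\|_{H^j}+\|u\|_{H^j}+1\big).
\]
With \eqref{eq:Hj} and Gronwall's lemma, this bounds the iterates in every $H^j$. \qed

\section{Global existence}\label{sec:global}

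From now on we assume \eqref{eq:shear}. Fix $N\ge3+\|\theta_0\|_{W^{2,24}}$ and let
\[
\tau_N=t_*\wedge\inf\{t\ge0\mid\|\theta(t)\|_{W^{2,24}}\ge N\}.
\]
After $\tau_N$ we replace $u$ and $f_\theta$ by zero and let $\theta$ be transported by the noise alone. Then \eqref{eq:maxpr} and the bounds on $u$ and $\omega$ from Proposition \ref{prop:V} hold for all times. We lift all functions to $\R^2\times[0,1]$.

A \emph{particle} starting at a bounded stopping time $\tau$ is a solution of
\[
dX=v(t,X,Z)\,dt+\sigma(Z)\,dW,\qquad dZ=w(t,X,Z)\,dt
\]
with an $\cF_\tau$-measurable initial point. By \eqref{eq:theta}, the particles form a flow of volume-preserving $C^1$ diffeomorphisms, and $d\theta=f_\theta\,dt$ along them.

By \eqref{eq:shear} we may use $(x,\sigma(z))$ as coordinates. A \emph{tangent vector} $(\xi,\eta)\in\R^2\times\R$ is a solution of the linearized equation in these coordinates, again with $\cF_\tau$-measurable initial value. By \eqref{eq:V2},
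\begin{equation}\label{eq:lin}
\begin{aligned}
d\xi&=\eta\,dW+O\big(L|\xi|+L^{1/2}|\eta|\big)\,dt,\\
d\eta&=\sigma'(Z)\,\xi\cdot\nabla w(t,X,Z)\,dt+O(L|\eta|)\,dt .
\end{aligned}
\end{equation}
The following proposition is the main estimate of the paper.

\begin{proposition}\label{prop:flow}
For every $q\ge4$ there is $C_q\ge1$, independent of $N$, such that for all $h\le(C_qL)^{-1}$, all bounded stopping times $\tau$, and all particles and tangent vectors starting at $\tau$,
\begin{equation}\label{eq:flow}
\Big\|\sup_{\tau\le t\le\tau+h}|\eta_t-\eta_\tau|\Big\|_{q|\tau}\le C_qLh\big(|\eta_\tau|+h^{-1/2}|\xi_\tau|\big).
\end{equation}
\end{proposition}

We prove it by induction on $h$. We say that $(A_h)$ holds if $hL\le1$ and if, for all $\delta\le1/2$ and all $\tau$, particles and tangent vectors as above,
\begin{equation}\tag{$A_h$}
\Big\|\sup_{\tau\le t\le\tau+\delta h}|\eta_t-\eta_\tau|\Big\|_{4|\tau}\le\delta|\eta_\tau|+(\delta/h)^{1/2}|\xi_\tau| .
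\end{equation}

\subsection{Estimates in a single layer}\label{sec:layer}

In this subsection we assume $(A_h)$. Fix $\tau$, a particle $(X,Z)$ starting at $\tau$, and a vertical scale $0<\zeta\lesssim1$. We write $\E$ for $\E_\tau$. The letters $r,s,t\in[0,1]$ denote rescaled times, so that $t$ stands for $\tau+ht$. Put
\[
B_t=\frac{W_{\tau+ht}-W_\tau}{\sqrt h},\qquad y=\frac{x-X}{\zeta\sqrt h},\qquad a=\frac{\sigma(z)-\sigma(Z)}\zeta .
\]
Derivatives of functions of $(y,a)$ are taken in $y$. Let $z_t(a)$ be the height corresponding to $a$ at time $t$, extended by $0$ or $1$ outside the fluid. Define
\[
U_t(a)=\sqrt h\,\zeta^{-1}\big(v(X,z_t(a))-v(X,Z)\big).
\]
Then $U_t(0)=0$, and $U_t$ has Lipschitz constant $O(\sqrt{hL})=O(1)$.

Let $(y_t,a_t)$ be the relative position of another particle and $(y'_t,a'_t)$ a tangent vector along it, in the same units. By \eqref{eq:V2} and $hL\le1$,
\begin{equation}\label{eq:rel}
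dy=a\,dB+\big(U_t(a)+O(|y|)\big)dt,\qquad dy'=a'\,dB+O(|y'|+|a'|)\,dt.
\end{equation}
Hypothesis $(A_h)$ becomes
\begin{equation}\label{eq:Aresc}
\Big\|\sup_{s\le r\le s+\delta}|a_r'-a_s'|\Big\|_{4|s}\le\delta|a_s'|+\sqrt\delta\,|y_s'|,\qquad\delta\le\tfrac12.
\end{equation}

For a kernel $\kappa(y,a)$ and $s\le t$ we define
\begin{gather*}
\av{\kappa}_t=\frac1\zeta\int_0^1\!\!\int_{\R^2}\theta\,\kappa(y,a)\,dy\,dz\quad\text{at time }t,\\
\av\kappa_{s,t}=\big\langle\kappa(y+Y_{s,t}(a),a)\big\rangle_s,\qquad Y_{s,t}(a)=a(B_t-B_s)+\int_s^tU_r(a)\,dr .
\end{gather*}
Thus $\av\kappa_{s,t}$ is the value that $\av\kappa_t$ would have if, after time $s$, each horizontal plane were only translated. By \eqref{eq:shear} the measure $dz/\zeta$ is comparable to $da$. So both quantities are $O(\|\kappa\|_{L^1})$.

Let $\mathcal K$ be the set of kernels supported in $\{|y|\le1,\ |a|\le3\}$ with Lipschitz constant at most $1$, and put $\kappa^m(y,a)=m^2\kappa(my,a)$.

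\begin{lemma}[Freezing]\label{lem:freeze}
Let $\delta=t-s>0$ and $1\le m\le\delta^{-51/100}$. Then
\[
\E\sup_{\kappa\in\mathcal K}\big|\av{\kappa^m}_t-\av{\kappa^m}_{s,t}\big|\lesssim\delta^{2/5}m^{-1}.
\]
\end{lemma}

\begin{proof}
The left-hand side is $O(1)$, so we may assume that $\delta$ is small. Put $\mu=\delta^{-1/100}$, so that $m\sqrt\delta\le\mu$, and put $\beta=B_t-B_s$. We condition on time $s$ and label particles by their relative position $(y,a)$ at that time. Let $\mathcal B$ be the part of the fluid where $m|y|\le8\mu^2$ and $|a|\le4$. In the variables $(my,a)$ this is a cylinder of volume $O(\mu^4)$ whose height is bounded from below.

\smallskip
\textbf{Step 1}: Comparison of trajectories.\\
The origin is a fixed point of the relative motion. Integrating \eqref{eq:Aresc} along the segment from the origin to $(y,a)$ gives
\[
\Big\|\sup_{s\le r\le t}|a_r-a|\Big\|_{4|s}\le\delta|a|+\sqrt\delta|y|.
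\]
By \eqref{eq:rel}, the error $e_r=y_r-y-Y_{s,r}(a)$ satisfies
\[
de_r=(a_r-a)\,dB_r+O\big(|a_r-a|+|y|+|Y_{s,r}(a)|+|e_r|\big)dr.
\]
The Burkholder--Davis--Gundy inequality yields $\|e_t\|_{4|s}\lesssim\delta^{3/2}|a|+\delta|y|$. For labels in $\mathcal B$ we get
\begin{equation}\label{eq:err}
\big\|m|e_t|+|a_t-a|\big\|_{4|s}\lesssim\mu^3\sqrt\delta/m .
\end{equation}

\smallskip
\textbf{Step 2}: With high probability only labels in $\mathcal B$ contribute.\\
Consider $E=\big(m(y_t-y-a\beta),\,a_t-a\big)$ as a function of $(my,a)$. At each point of $\mathcal B$ we have $\|E\|_{4|s}\lesssim\mu^3\sqrt\delta$, by \eqref{eq:err} and $|U_r(a)|\lesssim1$. The same bound holds for the gradient of $E$. To see this, apply \eqref{eq:rel} and \eqref{eq:Aresc} with $(y_s',a_s')=(0,1)$, and with $|y_s'|=1/m$, $a_s'=0$. By Sobolev's embedding,
\[
\E\sup_{\mathcal B}|E|^4\lesssim\mu^{16}\delta^2.
\]
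Hence the event
\[
\Omega'=\Big\{\sup_{\mathcal B}|E|\le\tfrac12,\ |\beta|\le\mu\sqrt\delta\Big\}
\]
fails with probability $O(\mu^{16}\delta^2)=O(\delta^{2/5}/m)$.

Let $\mathcal Q$ be the part of the fluid at time $t$ where $m|y|\le1$ and $|a|\le3$. On $\Omega'$, a label in $\mathcal B$ with $|a|=4$ has $|a_t|>3$. A label in $\mathcal B$ with $m|y|=8\mu^2$ has $m|y_t|\ge4\mu^2-\frac12>1$. So the image of the relative boundary of $\mathcal B$ does not meet $\mathcal Q$. The flow is a homeomorphism fixing the origin, and $\mathcal Q$ is connected. Therefore $\mathcal Q$ lies in the image of $\mathcal B$. On $\Omega'$ the integrand of $\av{\kappa^m}_{s,t}$ is also supported in $\mathcal B$.

\smallskip
\textbf{Step 3}: Conclusion.\\
On $\Omega'$ we write $\av{\kappa^m}_t$ as an integral over the labels in $\mathcal B$. The flow preserves $dy\,dz$, and $\theta$ changes by $O(\delta)$ along a particle. Hence, uniformly in $\kappa\in\mathcal K$,
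\[
\big|\av{\kappa^m}_t-\av{\kappa^m}_{s,t}\big|\lesssim\delta+m^2\int_{\mathcal B}\big(m|e_t|+|a_t-a|\big)\,dy\,da .
\]
By \eqref{eq:err} the expectation of the right-hand side is $O(\mu^7\sqrt\delta/m)$, and $\mu^7\sqrt\delta\le\delta^{2/5}$.
\end{proof}

Fix a radial function $\varphi\in C_c^\infty(\{|y|<1\})$ with integral $1$, and put $\varphi_m=m^2\varphi(m\,\cdot)$. The function $\varphi_2-\varphi_1$ is radial and has mean zero. So its Newtonian potential $n$ is smooth and supported in the unit disc. With $n_m=n(m\,\cdot)$ we have
\[
\Delta n_m=\varphi_{2m}-\varphi_m .
\]
From now on $m,m'$ range over $1,2,4,\dots,\overline m$, and all bounds are uniform in the cut-off $\overline m$. For a function $\varrho(a)$ we define the symmetric matrices
\[
\cT^m_t[\varrho]=\av{\varrho\,\nabla^2n_m}_t,\qquad\cT_t[\varrho]=\sum_m\cT_t^m[\varrho].
\]
Let $\cT_t^*$ be the supremum of $|\cT_t[\varrho]|$ over all $\varrho$ that are supported in $\{\frac12\le|a|\le2\}$ and have Lipschitz constant at most $1$. The pointwise bound is only $\cT_t^*\lesssim\log(2\overline m)$. In time average the logarithm disappears.

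\begin{lemma}[Riesz transforms along a particle]\label{lem:riesz}
We have $\E\int_0^1(\cT_t^*)^2\,dt\lesssim1$.
\end{lemma}

\begin{proof}
Let $\tilde\chi$ be smooth, supported in $\{\frac14\le|a|\le3\}$ and equal to $1$ on $\{\frac12\le|a|\le2\}$. For $j\ge1$ let $\varrho_j$ denote either $\tilde\chi(a)\cos((j-1)a)$ or $\tilde\chi(a)\sin(ja)$. We expand $\varrho$ in a Fourier series on $(-\pi,\pi)$ and use $\|\varrho\|_{H^1}\lesssim1$. This gives
\[
(\cT_t^*)^2\lesssim\sum_jj^{-2}|\cT_t[\varrho_j]|^2,
\]
where both choices of $\varrho_j$ are included in the sum. It therefore suffices to show
\begin{equation}\label{eq:logj}
\E\int_0^1|\cT_t[\varrho_j]|^2\,dt\lesssim\log^2(1+j).
\end{equation}

We drop $\varrho_j$ from the notation. For a symmetric $2\times2$ matrix, $|\cT|^2=(\operatorname{tr}\cT)^2-2\det\cT$. The trace telescopes:
\[
\operatorname{tr}\cT_t=\av{\varrho_j(\varphi_{2\overline m}-\varphi_1)}_t=O(1).
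\]
For the determinant we write
\[
\det\cT=\sum_{m,m'}\mathcal J^{m,m'},\qquad\mathcal J^{m,m'}=\cT^m_{11}\cT^{m'}_{22}-\cT^m_{12}\cT^{m'}_{12}=O(1).
\]
Fix $m,m'$. Let $m_+=\max(m,m')$ and define $\delta$ by $m_+=\delta^{-51/100}$. For $t\ge\delta$ put $s=t-\delta$, and define the functions
\[
\psi^m(\beta)=\big\langle a^{-2}\varrho_j(a)\,n_m(y+a\beta)\big\rangle_s,\qquad\beta\in\R^2 .
\]
They are determined at time $s$ and satisfy $|\nabla\psi^m|\lesssim1/m$ and $|\nabla^2\psi^m|\lesssim1$.

We apply Lemma \ref{lem:freeze} and then omit the drift in $Y_{s,t}$, which costs $O(m\delta)$. This gives
\[
\E\big|\cT^m_t-\nabla^2\psi^m(B_t-B_s)\big|\lesssim j\delta^{2/5},
\]
and likewise for $m'$. Write $\psi=\psi^m$ and $\tilde\psi=\psi^{m'}$, and denote derivatives in $\beta$ by subscripts. Then
\[
\psi_{11}\tilde\psi_{22}-\psi_{12}\tilde\psi_{12}=(\psi_1\tilde\psi_{22})_1-(\psi_1\tilde\psi_{12})_2=(\psi_{11}\tilde\psi_2)_2-(\psi_{12}\tilde\psi_2)_1 .
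\]
So this expression is the divergence of a vector field of size $O(1/m_+)$. The increment $B_t-B_s$ is Gaussian with covariance $\delta I$ and independent of the past. After an integration by parts against its density, the expectation of the expression is $O(\delta^{-1/2}/m_+)=O(m_+^{-1/51})$. The times $t<\delta$ contribute $O(\delta)$. Hence
\[
\Big|\E\int_0^1\mathcal J_t^{m,m'}\,dt\Big|\lesssim\min\big(1,\,jm_+^{-1/51}\big).
\]
Summing over the dyadic numbers $m,m'$ gives \eqref{eq:logj}.
\end{proof}

\begin{lemma}[Gain of one derivative]\label{lem:gain}
Let $\varrho_t(a)$ be adapted, supported in $\{\frac12\le|a|\le2\}$, and Lipschitz in $(t,a)$ with constant $O(1)$. Let $F$ be an $\R^2$-valued It\^o process with $dF=F'dB+F''dt$ and $|F|+|F'|+|F''|\lesssim1$. Then, for every stopping time $t'\le1$,
\[
\E\Big|\int_0^{t'}F_t\cdot\av{\varrho_t\nabla\varphi_{2\overline m}}_t\,dt\Big|\lesssim1 .
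\]
\end{lemma}

\begin{proof}
Put $\kappa_{m,t}=2a^{-2}\varrho_t(a)\nabla n_m(y)$, so that $\frac12a^2\Delta\kappa_{m,t}=\varrho_t\nabla(\varphi_{2m}-\varphi_m)$. Define
\begin{align*}
\Gamma^m_t&=\av{\tfrac12a^2\Delta\kappa_{m,t}}_t=O(m),& A^m_t&=\av{\kappa_{m,t}}_t=O(1/m),\\
H^m_t&=\av{a\nabla\kappa_{m,t}}_t=O(1),& E^m_t&=\av{U_t\cdot\nabla\kappa_{m,t}}_t=O(1).
\end{align*}

Divide $[0,1]$ into $m^2$ intervals of length $m^{-2}$. On an interval with left endpoint $s$, define $\hat\Gamma^m,\hat A^m,\hat H^m,\hat E^m$ by the same formulas, with $\kappa_{m,s}$ in place of $\kappa_{m,t}$ and $\av\cdot_{s,t}$ in place of $\av\cdot_t$. They obey the same pointwise bounds. Since $dY_{s,t}=a\,dB+U_t\,dt$, It\^o's formula gives on each interval the exact identity
\begin{equation}\label{eq:IT}
d\hat A^m=\hat\Gamma^m\,dt+\hat H^m\,dB+\hat E^m\,dt .
\end{equation}
By Lemma \ref{lem:freeze} and the Lipschitz continuity of $\varrho$ in time,
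\begin{multline}\label{eq:hat}
\E\Big[m^{-1}|\Gamma_t^m-\hat\Gamma_t^m|+m|A_t^m-\hat A_t^m|\\
+|H_t^m-\hat H_t^m|+|E_t^m-\hat E_t^m|\Big]\lesssim m^{-9/5}
\end{multline}
for every $t$. This also holds for the left limits at the partition points. At those points $\hat A^m=A^m$. So the absolute values of the jumps of $\hat A^m$ have a sum with expectation $O(m^2\cdot m^{-14/5})=O(m^{-4/5})$.

Now apply the product rule to $F\cdot\hat A^m$ on $[0,t']$ and use \eqref{eq:IT}. The boundary terms and $\int\hat A^m\cdot dF$ are $O(1/m)$ in $L^1$. The jumps contribute $O(m^{-4/5})$. In the remaining terms we remove the hats by \eqref{eq:hat}. This costs $O(m^{-4/5})$ in the time integrals. In the stochastic integral it costs $O(m^{-9/10})$, by It\^o's isometry and the boundedness of $H^m-\hat H^m$. We arrive at
\begin{multline*}
\int_0^{t'}F\cdot\Gamma^m\,dt=-\int_0^{t'}F\cdot H^m\,dB-\int_0^{t'}\big(F':H^m+F\cdot E^m\big)dt+R^m,\\
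\E|R^m|\lesssim m^{-4/5}.
\end{multline*}

We sum over $m$ before taking absolute values. The functions $a^{-1}\varrho_t$ and $a^{-2}\varrho_tU_t$ have Lipschitz constants $O(1)$. Therefore
\[
\Big|\sum_mH_t^m\Big|+\Big|\sum_mE_t^m\Big|\lesssim\cT_t^* .
\]
Also $\sum_m\Gamma_t^m=\av{\varrho_t\nabla\varphi_{2\overline m}}_t+O(1)$. The claim follows from It\^o's isometry and Lemma \ref{lem:riesz}.
\end{proof}

\subsection{Estimate for the flow}

We return to the original time variable. Let $b=\nabla\Delta^{-1}w$, which is well defined because $w$ has horizontal mean zero. Since $\partial_z^2w=-\dv\omega$, equation \eqref{eq:w} gives, for $t<\tau_N$,
\begin{equation}\label{eq:b}
\partial_tb=\nabla w-\nabla\cG\theta+\nabla\Delta^{-1}\dv(S-\nu\omega),\qquad\Delta b=\nabla w .
\end{equation}
We put $c(z)=(1+\frac12\sigma(z)^2)^{-1}$.

\begin{lemma}[$\nabla w$ along a particle]\label{lem:w}
Assume $(A_h)$, and let $(X,Z)$ be a particle starting at $\tau$. Let $F$ be an $\R^2$-valued It\^o process on $[\tau,\tau+h]$ with $dF=F'dW+F''dt$ and
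\[
|F|+h^{1/2}|F'|+h|F''|\le J,
\]
where $J>0$ is adapted, continuous and non-decreasing. Put
\[
I_t=\int_\tau^tF\cdot\nabla w(r,X,Z)\,dr.
\]
Then, for every $q>1$,
\[
\Big\|\sup_{\tau\le t\le\tau+h}|I_t|\Big\|_{q|\tau}\lesssim L\sqrt h\,\|J_{\tau+h}\|_{q|\tau}.
\]
\end{lemma}

\begin{proof}
We first take $J=1$ and show that
\begin{equation}\label{eq:L1}
\E_\tau|I_{\tau'}|\lesssim L\sqrt h
\end{equation}
for all stopping times $\tau'\in[\tau,\tau+h]$. Since $w=0$ after $\tau_N$, we may assume $\tau'\le\tau_N$.

\smallskip
\textbf{Step 1}: Replacing $w$ by $\cG\theta$.\\
Let $b^h=\sum_{k>h^{-1/2}}P_kb$. By \eqref{eq:V1} and \eqref{eq:V3},
\[
|b^h|\lesssim\sqrt h,\qquad|\partial_zb^h|\lesssim1,\qquad|\nabla b^h|\lesssim L.
\]
The frequencies $k\le h^{-1/2}$ of $\nabla w$ and $\nabla\cG\theta$ contribute $O(h^{-1/2})$. By \eqref{eq:V2} and \eqref{eq:V3},
\[
\sum_k\|P_k(S-\nu\omega)\|_\infty\lesssim L^{3/2}\le Lh^{-1/2}.
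\]
Hence \eqref{eq:b} and It\^o's formula give, along the particle,
\[
db^h=\big(c(Z)^{-1}\nabla w-\nabla\cG\theta+O(Lh^{-1/2})\big)dt+O(L)\,dW .
\]
Since $|w|\lesssim L\le1/h$, the process $\tilde F=c(Z)F$ satisfies the same bounds as $F$, up to a constant. The product rule for $\tilde F\cdot b^h$ shows that
\[
\E_\tau\Big|I_{\tau'}-\int_\tau^{\tau'}\tilde F\cdot\nabla\cG\theta(t,X,Z)\,dt\Big|\lesssim L\sqrt h .
\]

\smallskip
\textbf{Step 2}: Summation over the layers.\\
We have $\nabla\cG\theta(X,Z)=\int_0^1\cG(Z,z)\nabla\theta(X,z)\,dz$. We insert a dyadic partition of unity $\sum_\zeta\chi\big((\sigma(z)-\sigma(Z))/\zeta\big)$, with $\chi$ smooth and supported in $\{\frac12\le|a|\le2\}$. Since $|\nabla\theta|\lesssim N$, the terms with $\zeta\le1/N$ add up to $O(1)$. There remain $O(L)$ values of $\zeta$.

Fix one of them and use the rescaled variables of Section \ref{sec:layer}. Put $\varrho_t(a)=\chi(a)\cG(Z,z_t(a))$. This function satisfies the hypotheses of Lemma \ref{lem:gain}, because $h|w|\lesssim1$. The rescaled process $\tilde F$ satisfies them as well. Since $\theta\in C^1$,
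\[
\int_0^1\varrho_t(a)\nabla\theta(X,z)\,dz=-h^{-1/2}\lim_{\overline m\to\infty}\av{\varrho_t\nabla\varphi_{2\overline m}}_t .
\]
By Lemma \ref{lem:gain} and dominated convergence, this layer contributes $O(h\cdot h^{-1/2})$. Summing over $\zeta$ proves \eqref{eq:L1}.

\smallskip
\textbf{Step 3}: General $J$ and higher moments.\\
Let $\tau\le\tau_0\le\tau'\le\tau+h$ be stopping times. Let $\tau_i$ be the first time after $\tau_0$ at which $J=2^iJ_{\tau_0}$, or $\tau'$ if that is earlier. We apply \eqref{eq:L1}, with initial time $\tau_i$, to $F/(2^{i+1}J_{\tau_0})$ stopped at $\tau_{i+1}$. Summing over $i$ gives
\[
\E_{\tau_0}|I_{\tau'}-I_{\tau_0}|\lesssim L\sqrt h\,\E_{\tau_0}\sum_{i\ge0}2^iJ_{\tau_0}\mathbf 1_{\{\tau_i<\tau'\}}\lesssim L\sqrt h\,\E_{\tau_0}J_{\tau+h}.
\]
We conclude by the classical argument of Garsia and Neveu. Put $I^*=\sup_t|I_t|$. Let $\tau_0$ and $\tau'$ be the times at which $|I|$ reaches $\lambda$ and $2\lambda$, capped at $\tau+h$. Then
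\[
\lambda\,\PP(I^*\ge2\lambda\,|\,\cF_\tau)\lesssim L\sqrt h\,\E_\tau\big[J_{\tau+h}\mathbf 1_{\{I^*\ge\lambda\}}\big].
\]
Multiply by $\lambda^{q-2}$, integrate in $\lambda$, and use H\"older's inequality. The resulting power of $\|I^*\|_{q|\tau}$ may be divided out, because $I^*\lesssim NJ_{\tau+h}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flow}]
Let $hL\le1$. For a non-zero tangent vector put
\[
J_t=\sup_{\tau\le r\le t}\big(|\eta_r|+h^{-1/2}|\xi_r|\big),\qquad \mathcal E=\Big\|\sup_{\tau\le t\le\tau+h}|\eta_t-\eta_\tau|\Big\|_{q|\tau}.
\]
The coefficients in \eqref{eq:lin} are $O(N)$, so all conditional moments are finite. The first equation in \eqref{eq:lin}, Gronwall's lemma and the Burkholder--Davis--Gundy inequality give
\begin{equation}\label{eq:J}
\|J_{\tau+h}\|_{q|\tau}\lesssim J_\tau+\mathcal E .
\end{equation}
By the same equation, $F=h^{-1/2}\sigma'(Z)\xi$ satisfies $|F|+h^{1/2}|F'|+h|F''|\lesssim J$. If $(A_h)$ holds, then the second equation in \eqref{eq:lin} and Lemma \ref{lem:w} yield
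\begin{equation}\label{eq:close}
\mathcal E\le C'Lh\,(J_\tau+\mathcal E),
\end{equation}
where $C'\ge1$ does not depend on $h$ or $N$. If $h\le N^{-2}$, then \eqref{eq:close} holds without $(A_h)$, because $|\nabla w|\lesssim N$.

Put $C_q=2C'$. For $h\le(C_qL)^{-1}$, inequality \eqref{eq:close} implies \eqref{eq:flow}. So \eqref{eq:flow} holds for all sufficiently small $h$. Suppose that $h\le(C_qL)^{-1}$ and that \eqref{eq:flow} holds for all time steps up to $h/2$. Then $(A_h)$ holds, since $C_qLh\le1$ and $q\ge4$. Hence \eqref{eq:flow} holds for $h$. Finitely many doublings complete the proof.
\end{proof}

Fix a stopping time $\tau\le\tau_N$ and a number $t_0\in(0,1]$. Let $\Phi_t$, $\tau\le t\le\tau+t_0$, be the flow starting at $\tau$, written in the coordinates $(x,\sigma(z))$. For a random function $Y$ of the initial point we write $Y=O_*(A)$ if, for every $q<\infty$,
\[
\|Y\|_{L^q(\Omega\times M)}\le CA\,L^{C}N^{Ct_0},
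\]
with $C=C(q)$ independent of $N$, $\tau$ and $t_0$. By H\"older's inequality such bounds can be multiplied.

We iterate \eqref{eq:flow} and \eqref{eq:J} over at most $1+C_qLt_0$ intervals of length $(C_qL)^{-1}$. The determinant of $D\Phi_t$ is comparable to $1$. We obtain
\begin{equation}\label{eq:DPhi}
\Lambda:=\sup_t\big(|D\Phi_t|+|(D\Phi_t)^{-1}|\big)=O_*(1).
\end{equation}

\subsection{Higher order estimates}

Since $N$ measures two derivatives of $\theta$, we also need to estimate $D^2\Phi$. Here any bound by a power of $N$ below one suffices, so a cruder use of the It\^o--Tanaka trick is enough.

\begin{lemma}[Second derivatives of the flow]\label{lem:D2}
We have $\sup_t|D^2\Phi_t|=O_*(N_*)$.
\end{lemma}

\begin{proof}
The identities below hold for almost every initial point. They are justified by mollification, because $u\in L^{24}_tW^{2,24}$ and the flow preserves volume.

\smallskip
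\textbf{Step 1}: A decomposition of $\nabla^2w$ along particles.\\
Let $t<\tau_N$. By \eqref{eq:b}, the process $Q_1=\nabla b(t,X,Z)$ satisfies
\[
dQ_1=\big(c(Z)^{-1}\nabla^2w-\nabla^2\cG\theta+R\big)dt+\sigma(Z)\nabla^2b\,dW,
\]
where $R=\nabla^2\Delta^{-1}\dv(S-\nu\omega)+u\cdot D\nabla b$. By Proposition \ref{prop:V},
\[
|\nabla b|+|D\nabla b|\lesssim N_*,\qquad \|R\|_{L^q_{t,x,z}}\lesssim LN_*.
\]

For $\ell\in\R$ consider the horizontal Fourier multiplier $\mathcal R_\ell=(|\nabla|-\frac12\ell^2\Delta)^{-1}$, which satisfies $\frac12\ell^2\Delta\mathcal R_\ell=-1+|\nabla|\mathcal R_\ell$. We will use it with $\ell=\sigma(z)-\sigma(Z)$. Put
\[
Q_2=\int_0^1\cG(Z,z)\,\big(\nabla^2\mathcal R_\ell\theta\big)(t,X,z)\,dz .
\]
In the frame moving with $X$, the function $\theta(t,X+\cdot\,,z)$ has the differential
\[
\big[\tfrac12\ell^2\Delta\theta-\dv(v\theta)-\partial_z(w\theta)+v(X,Z)\cdot\nabla\theta+f_\theta\big]dt-\ell\,\nabla\theta\cdot dW .
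\]
We integrate by parts in $z$, using $w=0$ on $\partial M$. This gives
\begin{align*}
dQ_2={}&-\nabla^2\cG\theta\,dt-\int_0^1\cG\,\ell\,\nabla^3\mathcal R_\ell\theta\,dz\,dW\\
&+\int_0^1\cG\,\nabla^2\mathcal R_\ell\big[|\nabla|\theta-\dv(v\theta)+v(X,Z)\cdot\nabla\theta+f_\theta\big]dz\,dt\\
&+\int_0^1\big[\partial_z(\cG\mathcal R_\ell)\nabla^2(w\theta)+w(X,Z)\,\partial_Z(\cG\mathcal R_\ell)\nabla^2\theta\big]dz\,dt,
\end{align*}
where $\cG=\cG(Z,z)$ inside the integrals.

On bounded functions with horizontal frequency of size $k\ge1$ we have
\[
\|\mathcal R_\ell\|\lesssim(k+\ell^2k^2)^{-1},\qquad\|\partial_\ell\mathcal R_\ell\|\lesssim|\ell|k^2(k+\ell^2k^2)^{-2}.
\]
By \eqref{eq:shear}, the integrals of these bounds in $z$ are $O(k^{-3/2})$ and $O(k^{-1})$. So $Q_2$ and all three integrals above are bounded by a multiple of
\[
\sum_kk^{3/2}\big(L\|P_k\theta\|_\infty+\|P_k(u\theta)\|_\infty+\|P_kf_\theta\|_\infty\big)\lesssim LN_*,
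\]
by \eqref{eq:V2} and \eqref{eq:V3}. With $Q=Q_1-Q_2=O(LN_*)$ we conclude that
\begin{equation}\label{eq:D2w}
c(Z)^{-1}\nabla^2w\,dt=dQ-R\,dt+O(LN_*)\,dt+O(LN_*)\,dW .
\end{equation}

\smallskip
\textbf{Step 2}: The second variation.\\
Let $(\xi,\eta)$ and $(\tilde\xi,\tilde\eta)$ be two columns of $D\Phi$, and let $\Xi$ be the corresponding second derivative of $\Phi$. Put
\[
I_t=\int_\tau^t\sigma'(Z)\,\nabla^2w:(\xi\otimes\tilde\xi)\,dr .
\]
By the first equation in \eqref{eq:lin}, the process $c(Z)\sigma'(Z)\,\xi\otimes\tilde\xi$, its drift and its diffusion coefficient are all $O(L\Lambda^2)$. We insert \eqref{eq:D2w} into $I$ and integrate the term with $dQ$ by parts. Then \eqref{eq:DPhi}, the Burkholder--Davis--Gundy inequality and preservation of volume give $\sup_t|I_t|=O_*(N_*)$.

In our coordinates the noise is linear and the drift is $(v,\sigma'w)$. Apart from $\sigma'\nabla^2w$, the second derivatives of the drift are $O(|D^2v|+N_*)$. Therefore $\Xi-(0,I)$ vanishes at time $\tau$ and solves the linearized equation with the additional terms
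\[
R'\,dt+I\,(dW,0),\qquad|R'|\lesssim L|I|+(|D^2v|+N_*)\Lambda^2 .
\]
The noise in the linearized equation vanishes on horizontal vectors. So variation of constants produces no It\^o correction, and
\[
\Xi_t=(0,I_t)+D\Phi_t\int_\tau^t(D\Phi_r)^{-1}\big[R'\,dr+I\,(dW,0)\big].
\]
The claim follows from \eqref{eq:V4}, \eqref{eq:DPhi} and the Burkholder--Davis--Gundy inequality.
\end{proof}

\subsection{Proof of Theorem \ref{thm:global}}

Let $N$ be so large that $N'=N^{1/100}\ge3+\|\theta_0\|_{W^{2,24}}$, and take $\tau=\tau_{N'}$. For $\tau\le t\le(\tau+t_0)\wedge\tau_N$ we have
\[
\theta(t)\circ\Phi_t=\theta(\tau)+\int_\tau^tf_\theta(r)\circ\Phi_r\,dr .
\]
We differentiate twice and use $\|D\theta(\tau)\|_\infty\lesssim N'$. This gives
\[
\big(|D\theta(t)|+|D^2\theta(t)|\big)\circ\Phi_t\lesssim\Lambda^4\Big(|D^2\theta(\tau)|+N'\big(1+\sup_r|D^2\Phi_r|\big)\Big).
\]
The proof of \eqref{eq:DPhi} bounds the moments of $\Lambda$ conditionally on $\cF_\tau$, uniformly in the initial point. Also $\|D^2\theta(\tau)\|_{24}\lesssim N'$. Together with Lemma \ref{lem:D2}, this yields
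\[
\Big(\E\sup_{\tau\le t\le(\tau+t_0)\wedge\tau_N}\|\theta(t)\|_{W^{2,24}}^{24}\Big)^{1/24}\le CL^CN^{\frac1{100}+\frac{14}{15}+Ct_0},
\]
with $C\ge1$ independent of $N$ and $t_0$.

Fix $t_0=1/(50C)$. Then the right-hand side is $O(N^{97/100})$. On $\{\tau_N<t_*\}$ we have $\|\theta(\tau_N)\|_{W^{2,24}}=N$. So Markov's inequality gives
\begin{equation}\label{eq:step}
\PP\big(\tau_N<t_*,\ \tau_N\le\tau_{N^{1/100}}+t_0\big)\lesssim N^{-1/2}.
\end{equation}

The number $t_0$ does not depend on $N$. Let $j_*=\lceil t_*/t_0\rceil$ and $N_j=N^{100^{j-j_*}}$ for $0\le j\le j_*$. If $\tau_N<t_*$, then $\tau_{N_j}\le\tau_{N_{j-1}}+t_0$ for some $j\ge1$. Applying \eqref{eq:step} to each $N_j$, we obtain for large $N$
\[
\PP(\tau_N<t_*)\lesssim\sum_{j=1}^{j_*}N_j^{-1/2}\lesssim N^{-c},\qquad c=100^{-j_*}.
\]
By Theorem \ref{thm:max}, $\{\tau_*\le t_*\}\subset\{\tau_N<t_*\}$ for every $N$. Hence $\tau_*>t_*$ almost surely, and \eqref{eq:tail} follows. Since $t_*$ was arbitrary, the solution is global. \qed

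\begin{thebibliography}{99}
\bibitem{Ag} A. Agresti, \emph{On the absence of blow-up in the 3D Navier--Stokes equations with transport noise}, arXiv:2607.15140.
\bibitem{AHHS} A. Agresti, M. Hieber, A. Hussein, M. Saal, \emph{The stochastic primitive equations with transport noise and turbulent pressure}, Stoch. Partial Differ. Equ. Anal. Comput. 12 (2024).
\bibitem{BCD} H. Bahouri, J.-Y. Chemin, R. Danchin, \emph{Fourier Analysis and Nonlinear Partial Differential Equations}, Springer, 2011.
\bibitem{BKM} J. T. Beale, T. Kato, A. Majda, \emph{Remarks on the breakdown of smooth solutions for the 3-D Euler equations}, Comm. Math. Phys. 94 (1984).
\bibitem{BS} Z. Brze\'zniak, J. Slav\'ik, \emph{Well-posedness of the 3D stochastic primitive equations with multiplicative and transport noise}, J. Differential Equations 296 (2021).
\bibitem{CLT14a} C. Cao, J. Li, E. S. Titi, \emph{Local and global well-posedness of strong solutions to the 3D primitive equations with vertical eddy diffusivity}, Arch. Ration. Mech. Anal. 214 (2014).
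\bibitem{CLT14b} C. Cao, J. Li, E. S. Titi, \emph{Global well-posedness of strong solutions to the 3D primitive equations with horizontal eddy diffusivity}, J. Differential Equations 257 (2014).
\bibitem{CLT16} C. Cao, J. Li, E. S. Titi, \emph{Global well-posedness of the three-dimensional primitive equations with only horizontal viscosity and diffusion}, Comm. Pure Appl. Math. 69 (2016).
\bibitem{CLT17} C. Cao, J. Li, E. S. Titi, \emph{Strong solutions to the 3D primitive equations with only horizontal dissipation: near $H^1$ initial data}, J. Funct. Anal. 272 (2017).
\bibitem{CLT20} C. Cao, J. Li, E. S. Titi, \emph{Global well-posedness of the 3D primitive equations with horizontal viscosity and vertical diffusivity}, Phys. D 412 (2020).
\bibitem{CT07} C. Cao, E. S. Titi, \emph{Global well-posedness of the three-dimensional viscous primitive equations of large scale ocean and atmosphere dynamics}, Ann. of Math. 166 (2007).
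\bibitem{CT12} C. Cao, E. S. Titi, \emph{Global well-posedness of the 3D primitive equations with partial vertical turbulence mixing heat diffusion}, Comm. Math. Phys. 310 (2012).
\bibitem{Chae} D. Chae, \emph{Global regularity for the 2D Boussinesq equations with partial viscosity terms}, Adv. Math. 203 (2006).
\bibitem{DGTZ} A. Debussche, N. Glatt-Holtz, R. Temam, M. Ziane, \emph{Global existence and regularity for the 3D stochastic primitive equations of the ocean and atmosphere with multiplicative white noise}, Nonlinearity 25 (2012).
\bibitem{DT} A. Debussche, Y. Tsutsumi, \emph{1D quintic nonlinear Schr\"odinger equation with white noise dispersion}, J. Math. Pures Appl. 96 (2011).
\bibitem{FGL} F. Flandoli, L. Galeati, D. Luo, \emph{Delayed blow-up by transport noise}, Comm. Partial Differential Equations 46 (2021).
\bibitem{FGP} F. Flandoli, M. Gubinelli, E. Priola, \emph{Well-posedness of the transport equation by stochastic perturbation}, Invent. Math. 180 (2010).
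\bibitem{FL} F. Flandoli, D. Luo, \emph{High mode transport noise improves vorticity blow-up control in 3D Navier--Stokes equations}, Probab. Theory Related Fields 180 (2021).
\bibitem{HL} T. Y. Hou, C. Li, \emph{Global well-posedness of the viscous Boussinesq equations}, Discrete Contin. Dyn. Syst. 12 (2005).
\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov, N. N. Ural'ceva, \emph{Linear and Quasi-linear Equations of Parabolic Type}, Amer. Math. Soc., 1968.
\bibitem{LY} J. Li, G. Yuan, \emph{Global well-posedness of $z$-weak solutions to the primitive equations without vertical diffusivity}, arXiv:2107.07688.
\bibitem{LTW} J.-L. Lions, R. Temam, S. Wang, \emph{On the equations of the large-scale ocean}, Nonlinearity 5 (1992).
\bibitem{LPS} P.-L. Lions, B. Perthame, P. E. Souganidis, \emph{Stochastic averaging lemmas for kinetic equations}, S\'eminaire Laurent Schwartz, EDP et applications (2011--2012).
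\bibitem{LW} F. Luo, Q. Wang, \emph{Global stability and sharp decay for the two-dimensional non-rotating primitive equations without thermal diffusion}, arXiv:2610.16029.
\bibitem{LWD} F. Luo, Q. Wang, Z. Du, \emph{Local Hadamard well-posedness of the 2D primitive equations without thermal diffusion under strict stratification}, arXiv:2610.17995.
\bibitem{Saal} M. Saal, \emph{Primitive equations with half horizontal viscosity}, arXiv:1807.05045.
\bibitem{SS} M. Saal, J. Slav\'ik, \emph{Stochastic primitive equations with horizontal viscosity and diffusivity}, arXiv:2109.14568.
\bibitem{WZ} Q. Wang, M. Ziane, \emph{Global well-posedness and persistence of $H^2$ regularity for the three-dimensional primitive equations with horizontal and topography-adapted thermal diffusion}, arXiv:2610.14555.
\end{thebibliography}

\end{document}
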